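# An Anderson Transition for Light in Modulated Photonic Crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Maxwell operator of a three-dimensional photonic crystal whose modulation is periodic, but incommensurate with the crystal lattice. The crystal may be discontinuous, anisotropic and gyrotropic. We prove two statements for almost every relative shift of the two lattices. (1) For every analytic modulation, however strong, and almost every modulation lattice, the spectrum at low frequencies is *purely absolutely continuous*. (2) If the crystal has a complete band gap whose upper edge satisfies a non-degeneracy condition, then arbitrarily weak and slow modulations create *pure point spectrum* with exponentially decaying modes in the gap. Both regimes occur in one and the same medium. Light spreads ballistically in the first and remains trapped for all times in the second. The proof applies a single multiscale theorem to the Maxwell operator and to its Aubry dual.

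## 1 Introduction

Electrons in an aperiodic solid can be mobile at some energies and trapped at others. John [Joh87] proposed perturbed photonic crystals as media in which light does the same: long waves should propagate, while waves with frequencies in a band gap of the perfect crystal should localize. This is a spectral question, since the field $\Psi=(\mathbf E,\mathbf H)$ in a lossless medium with weights $W=\mathrm{diag}(\varepsilon,\mu)$ obeys

$$
i\partial_t\Psi=W^{-1}\,\mathrm{Rot}\,\Psi,\qquad \mathrm{Rot}:=\begin{pmatrix}0&i\nabla^\times\\-i\nabla^\times&0\end{pmatrix}. \tag{1.1}
$$

We consider the modulated crystals of De Nittis and Lein [DL14b] with a periodic modulation,

$$
W_{A,\theta}(x):=W(x)\,w(Ax+\theta),\qquad w=\mathrm{diag}(\tau_\varepsilon^{-2},\tau_\mu^{-2}),\qquad M_{A,\theta}:=W_{A,\theta}^{-1}\,\mathrm{Rot}. \tag{1.2}
$$

Both $W$ and $w$ are $\mathbb Z^3$-periodic. The real $3\times3$ matrix $A$ fixes the size, shape and orientation of the modulation lattice, and $\theta\in\mathbb T^3=\mathbb R^3/\mathbb Z^3$ fixes its position.

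For modulations on a length scale $\lambda^{-1}\gg1$, De Nittis and Lein approximate the dynamics up to an error $\mathcal O(\lambda^\infty(1+|t|))$. In the periodic case their leading term is a *Harper–Maxwell operator*, and they expect the spectral phenomena of Harper's equation to reappear for light. An approximation of this kind cannot decide whether light eventually escapes, because the spectral type is unstable under arbitrarily small perturbations.

We *prove, for the full Maxwell operator, that a single modulated crystal transports light ballistically in one frequency range and traps it forever in another.* Following [FK02], we call such a coexistence an Anderson transition. There are three results.

* **Extended light (Theorem 4.1).** For every crystal, every analytic $w$ and almost every $(A,\theta)$, the spectrum in some interval $(0,\omega_1]$ is non-empty and purely absolutely continuous. No smallness assumption is made.
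* **Localized light (Theorem 5.2).** Let $w$ be a superlattice of bumps with large period $L$. Suppose the frequencies which one bump creates in a band gap depend on its position in the crystal. Then in compact parts of the gap the spectrum is pure point and light is dynamically localized, except for a fraction $\mathcal O(L^{-\infty})$ of the superlattices near a given one.
* **The transition (Theorem 6.1).** Under a condition on the Bloch waves at the band edge, generic weak and slowly varying bumps produce both regimes. Every crystal with a complete gap meets this condition after an arbitrarily small deformation.

The two halves of the argument run in parallel:

$$
\begin{array}{ccccc}
M_{A,\theta}&\xrightarrow{\ \text{unit cells}\ }&K(A,\theta,\omega)&\xrightarrow{\ \text{localization}\ }&\text{trapped light}\\[2pt]
\Big\downarrow{\scriptstyle\text{Aubry duality}}&&&&\\[2pt]
\widehat M_{A,k}&\xrightarrow{\ \text{harmonics of }w\ }&\widehat K(A,k,\omega)&\xrightarrow{\ \text{localization}\ }&\text{extended light}
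\end{array}
$$

The operators $K$ and $\widehat K$ of **Section 2** are exact counterparts of the Harper–Maxwell operator. They are quasi-periodic matrices on $\mathbb Z^3$ whose entries act on an infinite-dimensional space. **Section 3** proves a localization theorem for such matrices, building on Bourgain's method [Bou07].

In **Section 4** we apply it to $\widehat K$, where the small parameter is the frequency itself. This yields a complete set of quasi-periodic Bloch waves. A further argument shows that their group velocities do not vanish, which excludes singular spectrum. In **Section 5** we apply the same theorem to $K$, where the small parameter is the tunneling between bumps. **Section 6** combines the two. Earlier work and the limits of our results are discussed in **Section 7**, and **Section 8** contains the deferred proofs.

## 2 Setup

We use the maximum norm on $\mathbb Z^3$ and write $\langle n\rangle=1+|n|$ and $Q_R=\{n\in\mathbb Z^3:|n|\le R\}$. The projection onto sequences supported in $Q_R$ is $1_R$. Lebesgue measure is denoted by $|\cdot|$, and subscripts on sets denote sections.

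### 2.1 The modulated Maxwell operator

The following is assumed throughout. Other crystal lattices reduce to $\mathbb Z^3$ by a linear change of coordinates.

**Assumption 2.1 (Material weights).**
(i) *$\varepsilon,\mu\in L^\infty(\mathbb R^3,\mathrm{Mat}_{\mathbb C}(3))$ are hermitian, $\mathbb Z^3$-periodic and uniformly positive.*
(ii) *$\tau_\varepsilon,\tau_\mu:\mathbb T^3\to(0,\infty)$ are real analytic.*

On the domain of $\mathrm{Rot}$, the operator $M_{A,\theta}$ is selfadjoint for the energy scalar product $\langle\Psi,\Phi\rangle_W=\langle\Psi,W_{A,\theta}\Phi\rangle$. For $w=1$ we write $M_0$. Its Bloch fibers depend analytically on the quasi-momentum and have discrete spectrum away from $0$ [DL14a].

Fields with spectral support away from $0$ lie in the range of $M_{A,\theta}$, so they satisfy both Gauss laws exactly. The map $(\mathbf E,\mathbf H)\mapsto(\mathbf E,-\mathbf H)$ anticommutes with $M_{A,\theta}$, so it suffices to treat $\omega>0$. For real weights, real solutions are obtained by taking real parts.

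On plane waves $e^{2\pi i\xi\cdot x}$, $\mathrm{Rot}$ acts as a hermitian $6\times6$ matrix $\Sigma(\xi)$. It is linear in $\xi$, and its eigenvalues are $0$ and $\pm2\pi$ times the Euclidean length of $\xi$.

### 2.2 The lattice representation

Let $\mathfrak h=L^2([0,1)^3,\mathbb C^6)$. Setting $\psi_n=\Psi(\cdot+n)$ identifies $L^2(\mathbb R^3,\mathbb C^6)$ with $\ell^2(\mathbb Z^3,\mathfrak h)$. Define the bounded operator

$$
K(A,\theta,\omega):=(\mathrm{Rot}-i)^{-1}(\mathrm{Rot}-\omega W_{A,\theta})=1+(\mathrm{Rot}-i)^{-1}(i-\omega W_{A,\theta}). \tag{2.1}
$$

It has the same kernel as $M_{A,\theta}-\omega$. Taking adjoints shows that it is invertible, or Fredholm, exactly when $M_{A,\theta}-\omega$ is.

Conjugation with $e^{\phi(x)}$ changes $\mathrm{Rot}$ by an operator of norm at most $\|\nabla\phi\|_\infty$. By this Combes–Thomas argument, the blocks $G_{n-m}$ of $(\mathrm{Rot}-i)^{-1}$ decay exponentially. We have

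$$
K_{nm}=\delta_{nm}+G_{n-m}\bigl(i-\omega W(y)\,w(Ay+Am+\theta)\bigr),\qquad y\in[0,1)^3. \tag{2.2}
$$

### 2.3 The dual representation

Expand a family of fields as $\Psi_\theta=\sum_m e^{2\pi im\cdot\theta}\Psi^m$ and put

$$
\psi_m(k):=\sum_n e^{-2\pi i(k+A^Tm)\cdot n}\,\Psi^m(\cdot+n)\in\mathfrak h .
$$

This is a unitary map from $L^2(\mathbb T^3\times\mathbb R^3,\mathbb C^6)$ onto $L^2(\mathbb T^3,\ell^2(\mathbb Z^3,\mathfrak h))$. Inserting the Fourier series of $w$ shows that it turns $\int^\oplus M_{A,\theta}\,d\theta$ into $\int^\oplus\widehat M_{A,k}\,dk$, where

$$
\widehat M_{A,k}=\widehat W^{-1}\widehat{\mathrm{Rot}}_k,\qquad \widehat{\mathrm{Rot}}_k=\bigoplus_m\mathrm{Rot}_{k+A^Tm},\qquad \widehat W_{mm'}=W(y)\,\hat w_{m-m'}\,e^{2\pi i(m-m')\cdot Ay}.
$$

Here $\mathrm{Rot}_k$ is the Floquet fiber of $\mathrm{Rot}$, so $(\mathrm{Rot}_k-i)^{-1}=\sum_ne^{-2\pi ik\cdot n}G_n$. The operator $\widehat W$ is bounded and uniformly positive. Multiplication by $e^{2\pi ij\cdot\theta}$ becomes

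$$
\psi_m(k)\longmapsto\psi_{m-j}(k+A^Tj). \tag{2.3}
$$

We define $\widehat K(A,k,\omega)$ by (2.1), using $\widehat{\mathrm{Rot}}_k$ and $\widehat W$.

To compare different values of $k$, we always expand $\psi_m$ in the waves $e^{2\pi i\xi\cdot y}$ with $\xi=k+A^Tm+n$, $n\in\mathbb Z^3$. In these coordinates $\widehat W$ does not depend on $k$, and $\widehat{\mathrm{Rot}}_k$ acts on the mode $(m,n)$ as $\Sigma(\xi)$.

### 2.4 Basic estimates

The infinite-dimensional kernel of $\mathrm{Rot}$ is controlled by the positivity of the weights.

**Lemma 2.2.** *Let $D$ be selfadjoint, $\operatorname{Re}V\ge c>0$ and $\|V\|\le C$. There is $C_0=C_0(c,C)\geq 1$ such that for all $\omega>0$ the operators $K=1+(D-i)^{-1}(i-\omega V)$ and $\Pi=1_{(0,C_0\omega]}(|D|)$ satisfy*

$$
\|\psi\|\le C_0\bigl((1+\omega^{-1})\|K\psi\|+\|\Pi\psi\|\bigr).
$$

*Proof.* Write $\psi=g+\Pi\psi+u$ with $g\in\ker D$ and $u$ in the spectral subspace $|D|>C_0\omega$. Projecting $K\psi$ onto that subspace gives $\|u\|\le(1+\omega^{-1})\|K\psi\|+C\|\psi\|/C_0$. Pairing $K\psi$ with $g$ gives $c\|g\|\le\omega^{-1}\|K\psi\|+C\|u\|+C\|\Pi\psi\|$. Now take $C_0$ large. ∎

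In both representations $\|\Pi1_{\{n\}}\|_{\mathrm{HS}}\le C$ for bounded $\omega$. In the first, $\Pi$ is a compactly supported Fourier multiplier; in the second it has bounded rank at each site. Thus $\Pi1_R$ has at most $CR^3$ singular values above $1/(2C_0)$, and

$$
\|K\psi\|\ge c\,\omega\|\psi\|\quad\text{on a subspace of }\ell^2(Q_R,\mathfrak h)\text{ of codimension at most }CR^3. \tag{2.4}
$$

The same holds for $\widehat K$.

Next suppose $\|\psi\|=1$ and $\|\widehat K(A,k,\omega)\psi\|\le\nu$. The *quasimode* $\varphi:=\psi-\widehat K\psi$ lies in the domain of $\widehat{\mathrm{Rot}}_k$, and $(\widehat{\mathrm{Rot}}_k-\omega\widehat W)\varphi=(\omega\widehat W-i)\widehat K\psi=\mathcal O(\nu)$. Two quasimodes, for $(k,\omega)$ and $(k',\omega')$, therefore satisfy

$$
(\omega'-\omega)\langle\varphi,\widehat W\varphi'\rangle=\langle\varphi,\Sigma(k'-k)\varphi'\rangle+\mathcal O(\nu). \tag{2.5}
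$$

Finally we need a criterion of Shnol type, proved in Section 8.1.

**Lemma 2.3.** *Let $(M,K)$ be the pair of operators of either representation, and let $I\subset(0,\infty)$ be compact. Then $\langle n\rangle^{-2}1_I(M)$ is Hilbert–Schmidt. If for each $\omega\in I$ all solutions of $K\psi=0$ with $\|\psi_n\|\le\langle n\rangle^2$ are square summable, then the spectrum of $M$ in $I$ is pure point.*

## 3 Multiscale analysis

Fix $\gamma_0>0$; constants in this section may depend on it. The parameter $p=(A,\theta,\omega)$ ranges over $\mathcal P=\mathcal Q\times\mathbb T^3\times I$. Here $\mathcal Q$ is a cube of $3\times3$ matrices with side at most $1$, and $I$ is a compact interval.

**Definition 3.1 (Tame families).** *A family $K(p)$ of operators on $\ell^2(\mathbb Z^3,\mathfrak h)$ is $N$-tame if $|I|\le N$ and the following hold.*

* (T1) *$K_{n+j,m+j}(A,\theta,\omega)=K_{nm}(A,\theta+Aj,\omega)$.*
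* (T2) *$K_{nm}$ extends holomorphically to the complex parameters within $1/N$ of $\mathcal P$ in $(\theta,\omega)$ and within $1/(N(1+|n|+|m|))$ in $A$. There, $\|K_{nm}\|\le Ne^{-4\gamma_0|n-m|}$.*
* (T3) *For each $p\in\mathcal P$ and $R\ge1$, we have $\|K(p)\psi\|\ge\|\psi\|/N$ on a closed subspace of $\ell^2(Q_R,\mathfrak h)$ of codimension at most $NR^3$.*

By Section 2, both $K$ and $\widehat K$ are tame for small $\gamma_0$, the latter with $(A^T,k)$ in the role of $(A,\theta)$.

We impose no boundary conditions on finite boxes, since these would create surface modes. Instead we use

$$
\nu_R(p):=\inf\{\|K(p)\psi\|:\ \psi=1_R\psi,\ \|\psi\|=1\},\qquad [\psi]_{x,\gamma}:=\sup_ze^{-\gamma|z-x|}\|\psi_z\| .
$$

**Definition 3.2 (Regular sites).** *A site $x$ is $(\gamma,t)$-regular if all polynomially bounded $\psi$ satisfy*

$$
\|\psi_x\|\le\tfrac12[\psi]_{x,\gamma}+e^t[K\psi]_{x,\gamma}.
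$$

Regularity persists when $\gamma$ decreases or $t$ increases. If all sites outside a set $\mathcal S$ are regular, there is a maximum principle:

$$
[\psi]_{x,\gamma}\le\max\Bigl\{\sup_{z\in\mathcal S}e^{-\gamma|z-x|}\|\psi_z\|,\ 2e^t[K\psi]_{x,\gamma}\Bigr\}. \tag{3.1}
$$

Indeed, for regular $z$ the triangle inequality gives $e^{-\gamma|z-x|}\|\psi_z\|\le\frac12[\psi]_{x,\gamma}+e^t[K\psi]_{x,\gamma}$. In particular,

$$
\nu_R\ge\tfrac12(2R+1)^{-3/2}e^{-t}\quad\text{if all sites of }Q_R\text{ are }(\gamma,t)\text{-regular}. \tag{3.2}
$$

A semi-algebraic set has *complexity* at most $B\ge2$ if membership is decided by the signs of polynomials whose degrees add up to at most $B$. For this purpose $\mathbb T^3$ is identified with $[0,1)^3$.

**Definition 3.3 (Starting condition).** *A semi-algebraic set $X\subset\mathcal P$ has type $(\gamma,t,s)$ on $\mathcal A\subset\mathcal Q$ if for all $A\in\mathcal A$ and $\omega\in I$ we have $|X_{A,\omega}|\le e^{-s}$, and the origin is $(\gamma,t)$-regular for all $\theta\notin X_{A,\omega}$.*

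*The starting condition holds on $\mathcal A$ at scale $N$ with rate $\gamma$ if there are sets $X_1,X_2$ of complexity at most $N$ and of types $(\gamma,t_1,s_1)$, $(\gamma,t_2,s_2)$, where*

$$
(\log N)^2\le s_1,\qquad(\log N)^2\le t_1\le t_2\le N,\qquad s_2\ge16\,t_1 .
$$

**Theorem 3.4 (Localization for tame families).** *Let $N\ge N_*(\gamma_0)$ be an integer. Suppose $K$ is $N$-tame and the starting condition holds on a measurable set $\mathcal A_0$ at scale $N$ with rate $3\gamma_0/4$. Then there is $\mathcal A\subset\mathcal A_0$ with $|\mathcal A_0\setminus\mathcal A|\le1/N$ and the following properties.*

(a) *For almost every $(A,\theta)\in\mathcal A\times\mathbb T^3$ and every $\omega\in I$, each solution of $K\psi=0$ with $\|\psi_n\|\le\langle n\rangle^2$ satisfies $\|\psi_n\|\le e^{-\gamma_0|n|/6}$ for all large $n$. Moreover,*

$$
\|\psi_z\|\,\|\psi_n\|\le C_z\,e^{-|n|^c}\qquad(z,n\in\mathbb Z^3), \tag{3.3}
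$$

*where $c>0$ and $C_z$ do not depend on $\omega$ or $\psi$.*

(b) *Along a sequence of integers $R\to\infty$, we have $|\{\theta:\nu_R(A,\theta,\omega)<e^{-2\sqrt R}\}|=\mathcal O(R^{-\infty})$, uniformly in $A\in\mathcal A$ and $\omega\in I$.*

The proof rests on four statements, which are established in Section 8.

**Lemma 3.5 (Resonant sets).** *Let $K$ be $N$-tame, let $D\geq 1$, and let $u\ge(\log ND)^2$ be large. There is a set $Y(D,u)$ of complexity at most $(NDu)^C$, with $C$ absolute, such that*

$$
\{\nu_D\le e^{-u}\}\subset Y(D,u)\subset\{\nu_D\le e^{-u/2}\}.
$$

We abbreviate $Y^R:=Y(R^7,R^6)$ and call $\{R<|n|\le R^8\}$ the *$R$-shell*.

**Proposition 3.6 (Regular shells).** *Let $K$ be $N$-tame, $\gamma\in[\gamma_0/2,\gamma_0]$, and let $R\ge\max\{t,\log N\}$ be large. If the $R$-shell consists of $(\gamma,t)$-regular sites and $p\notin Y^R$, then the origin is $(\gamma(1-3/R),R^8)$-regular.*

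In the next two statements $K$ is $N$-tame, and the starting condition holds on $\mathcal A$ at scale $N$ with a rate in $[\gamma_0/2,\gamma_0]$. We assume $N^2\le R\le N^P$, where $P$ is fixed and $N$ is large depending on $P$. Let $X^R$ be the set of $p$ such that $(A,\theta+An,\omega)\in X_1$ for some $n$ in the $R$-shell.

**Proposition 3.7 (Resonances are rare).** *For $A\in\mathcal A$ and $\omega\in I$ we have $|(Y^R\setminus X^R)_{A,\omega}|\le e^{-R}$.*

**Proposition 3.8 (Multiple resonances).** *There is an absolute integer $q\geq 2$ with the following properties.*

(i) *Put $R_j=R^{q^j}$. For all $A\in\mathcal A$ outside a set of measure $1/R$, no point $(A,\theta,\omega)$ belongs to all of $X^{R_1},\dots,X^{R_5}$.*

(ii) *For all $(A,\theta)\in\mathcal A\times\mathbb T^3$ outside a set of measure $3/N$ and every $\omega\in I$, we have $(A,\theta+An,\omega)\notin X_1$ either for all $|n|\le N$ or for all $N^q\le|n|\le N^P$.*

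*Proof of Theorem 3.4.* Suppose the starting condition holds at scale $N$ with rate $\gamma$. Define

$$
X':=\bigcap_{j=1}^5\bigl(X^{R_j}\cup Y^{R_j}\bigr).
$$

Its complexity is at most $R^{q_1}$ for an absolute integer $q_1\ge8q^5$. Outside $X'$ the origin is $(\gamma(1-3/R),R^{q_1})$-regular by Proposition 3.6. Remove the matrices excluded in Proposition 3.8(i). Above the remaining ones, each point of $X'$ lies in some $Y^{R_j}\setminus X^{R_j}$. Hence $|X'_{A,\omega}|\le e^{-R}$ by Proposition 3.7.

Carry this out for $R=N^2$ and for $R=N^{4q_1}$. The two resulting sets verify the starting condition at scale $N^{4q_1^2}$ with rate $\gamma(1-3N^{-2})$, and we have removed matrices of measure at most $2N^{-2}$. Iteration gives the starting condition at all scales $N_0=N$, $N_{l+1}=N_l^{4q_1^2}$, with rate $\gamma=\gamma_0/2$, on a set $\mathcal A$ with $|\mathcal A_0\setminus\mathcal A|\le1/N$.

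Part (b) follows from (3.2) with $R=N_l^2$. The exceptional phases have measure at most $(2R+1)^3e^{-(\log N_l)^2}$.

For (a), apply Proposition 3.8(ii) at each scale with $N_l^P=N_{l+1}^{2q}$. By Borel–Cantelli, for almost every $(A,\theta)$ its conclusion holds for all large $l$. Then (3.1) shows that at least one of the following is true:

$$
\begin{aligned}
\|\psi_z\|&\le e^{-\gamma N_l/3}&&\text{for all }|z|\le N_l/2,\\
\|\psi_n\|&\le e^{-\gamma|n|/3}&&\text{for all }2N_l^q\le|n|\le2N_{l+1}^q .
\end{aligned}
$$

If $\psi\ne0$, the first alternative fails for large $l$, which gives exponential decay. For $z$ and $n$ in the indicated ranges, either alternative gives $\|\psi_z\|\|\psi_n\|\le e^{-|n|^c}$. This proves (3.3). ∎

## 4 Extended states at low frequencies

**Theorem 4.1 (Extended light).** *Under Assumption 2.1, for almost every $A$ there is $\omega_1>0$ with the following properties.*

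(i) *For almost every $\theta$, the spectrum of $M_{A,\theta}$ in $(0,\omega_1]$ is purely absolutely continuous and accumulates at $0$.*

(ii) *Let $\Psi_\theta=g(M_{A,\theta})\Psi$, where $g\in C_c^\infty(0,\omega_1)$ and $\Psi\in L^2$ has compact support. Unless $\Psi_\theta=0$ for almost every $\theta$,*

$$
\lim_{t\to\infty}\frac1{t^2}\sum_{a=1}^3\int_{\mathbb T^3}\bigl\|x_a\,e^{-itM_{A,\theta}}\Psi_\theta\bigr\|_W^2\,d\theta\in(0,\infty). \tag{4.1}
$$

### 4.1 Localization in the dual representation

Let $\mathcal Q$ be a unit cube. Choose $\gamma_0$ so small that (T2) holds for $\widehat K$ and that $e^{-2\gamma_0|m|}\widehat We^{2\gamma_0|m|}$ is bounded with uniformly positive real part. On $I=[\delta,2\delta]$ the family $\widehat K$ is then $C/\delta$-tame.

**Proposition 4.2.** *For small $\delta$, Theorem 3.4 applies to $\widehat K$ on $[\delta,2\delta]$, with $N\ge\delta^{-1}$ and $|\mathcal Q\setminus\mathcal A_0|\le\delta$.*

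*Proof.* Apply Lemma 2.2 to $e^{-2\gamma_0|m|}\psi$ and the conjugated weight. The projection $\Pi$ vanishes at the site $m$ unless $m$ is *resonant*, by which we mean $\operatorname{dist}(k+A^Tm,\mathbb Z^3)\le C_0\delta$. If $Q_d$ contains no resonant site, we obtain

$$
\|\psi_0\|\le C\delta^{-1}[\widehat K\psi]_{0,\gamma_0}+Ce^{-\gamma_0d/2}[\psi]_{0,\gamma_0}.
$$

Fix $d$ large, independently of $\delta$. Every site at distance more than $d$ from all resonant sites is then $(\gamma_0,\log(C/\delta))$-regular.

Define $\mathcal A_0$ by the condition $\operatorname{dist}(A^Tm,\mathbb Z^3)\ge2\delta^{1/2}$ for $0<|m|\le\delta^{-1/10}$. Its complement has measure at most $C\delta^{3/2-3/10}\le\delta$. For $R=\delta^{-1/1000}$ and $R=\delta^{-1/100}$ put

$$
X:=\{Q_d\text{ contains a resonant site}\}\cap Y^R .
$$

If $m_0\in Q_d$ is resonant, all other $m\in Q_{R^8+d}$ satisfy $\operatorname{dist}(k+A^Tm,\mathbb Z^3)\ge\delta^{1/2}$. So the $R$-shell is regular. By Proposition 3.6, the origin is $(3\gamma_0/4,R^8)$-regular outside $X$.

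It remains to bound $|X_{A,\omega}|$. Fix $m_0$ and a unit vector $e$, and consider the ray $k=-A^Tm_0+se$ with $0<s\le C_0\delta$. At each point of $X_{A,\omega}$ on this ray there is a quasimode $\varphi$ with error $\nu=2e^{-R^6/2}$. It lies within $\nu$ of a unit vector supported in $Q_{R^7}$.

Write $\varphi=v+g+u$. Here $v\in\mathbb C^6$ is the mode $(m_0,0)$, $g$ is the part of the other modes in $\ker\widehat{\mathrm{Rot}}_k$, and $u$ is the rest. We have $\|\widehat{\mathrm{Rot}}_ku\|\le C\delta$, and the other modes over $Q_{R^7}$ have momenta of length at least $\delta^{1/2}$. Hence $\|u\|\le C\delta^{1/2}$, and

$$
s\langle v,\Sigma(e)v\rangle=\omega\langle\varphi,\widehat W\varphi\rangle-\langle u,\widehat{\mathrm{Rot}}_ku\rangle+\mathcal O(\nu)\ge c\,\delta .
$$

Therefore $\langle v,\Sigma(e)v\rangle\ge c$.

Let $\varphi'=v'+g'+u'$ belong to a second point $s'\ne s$. Since $\widehat{\mathrm{Rot}}_kg=0=\widehat{\mathrm{Rot}}_{k'}g'$, we have $\langle g,\Sigma(e)g'\rangle=0$. Equation (2.5) now gives

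$$
|\langle v,\Sigma(e)v'\rangle|\le C\nu/|s-s'|+C\delta^{1/2}.
$$

Thus $\|v-v'\|\ge c$ whenever $|s-s'|\ge C'\nu$. A ball in $\mathbb C^6$ contains only boundedly many such vectors, so the admissible $s$ have measure at most $C\nu$.

Integrating over $e$ and summing over $m_0$ gives $|X_{A,\omega}|\le e^{-R}$. Our two sets have type $(3\gamma_0/4,R^8,R)$. They verify the starting condition at scale $N=\lceil\delta^{-C}\rceil$. ∎

### 4.2 The group velocity

Fix $I=[\delta,2\delta]$ and a matrix $A$ for which Theorem 3.4(b) holds and (a) holds for almost every $k$. By Lemma 2.3, $\widehat M_{A,k}$ has pure point spectrum in $I$ for almost every $k$, with exponentially decaying eigenvectors. For an eigenvector with $\langle\psi,\widehat W\psi\rangle=1$, we call

$$
v(\psi):=\bigl(\langle\psi,\Sigma(e_a)\psi\rangle\bigr)_{a=1,2,3}
$$

its *velocity*.

A *patch* is a compact set $Z\subset(0,1)^3$ of positive measure with a continuous family of such eigenpairs $(f(k),\psi(k))$, where $f(k)\in I$ and $\|\psi_m(k)\|\le Ce^{-\gamma_0|m|/6}$ uniformly on $Z$. By Lusin's theorem, every measurable family of eigenpairs on a set of positive measure restricts to a patch. On a patch, (2.5) with $\nu=0$ gives, uniformly,

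$$
f(k')-f(k)=v(\psi(k))\cdot(k'-k)+o(|k'-k|). \tag{4.2}
$$

**Proposition 4.3.** *For almost every $k$, no eigenvector of $\widehat M_{A,k}$ with eigenvalue in $I$ has velocity zero.*

*Proof.* Otherwise, measurable selection gives a patch with $v=0$. We will show that $f$ then concentrates on too few frequencies. The properties (S1)–(S4) of semi-algebraic sets used here are listed in Section 8.3.

*Step 1: algebraic approximation.* Truncating $\psi(k)$ gives $\nu_R(k,f(k))\le e^{-c_1R}$ for large integers $R$. Hence the graph of $f$ lies in $Y:=Y(R,c_1R)_A$. Put $\eta_R=e^{-c_1R/4}$.

No section $Y_k$ contains an interval of length $\eta_R$. If one did, we could choose $J=NR^3+1$ equidistant points $\omega_j$ in it, and unit vectors $\psi^j$ supported in $Q_R$ with $\|\widehat K(k,\omega_j)\psi^j\|\le2\eta_R^2$. By (2.5), $|\langle\psi^i,\widehat W\psi^j\rangle|\le CJ\eta_R$ for $i\neq j$. These vectors would span a $J$-dimensional space on which $\widehat K(k,\omega_j)$ has norm at most $CJ\eta_R$. This contradicts (T3).

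By (S4), the endpoints of the components of the sections $Y_k$ form the graphs of at most $R^C$ functions of complexity $R^C$, which we call *branches*. For $k\in Z$, select the first branch $g$ with $|g(k)-f(k)|\le\eta_R$. Let $s_R(k)=\nabla g(k)$, which exists almost everywhere.

*Step 2: $s_R\to0$ in measure.* Given $\epsilon>0$, use (4.2) to find $r$ with $|f(k)-f(k')|\le\epsilon|k-k'|/2$ for $|k-k'|\le r$. On a line in direction $e_a$, the set where $|\partial_ag|>\epsilon$ splits into at most $R^C/r$ intervals of length at most $r$. Two points of $Z$ in one such interval which both select $g$ are at most $4\eta_R/\epsilon$ apart. Hence $\{|s_R|>\epsilon\}$ has measure at most $C_\epsilon R^C\eta_R$.

*Step 3: the convergence is exponential.* Let $g$ and $g'$ be branches for $R$ and $R+1$. Consider the set where $|g-g'|\le2\eta_R$ and $|\partial_a(g-g')|\ge\eta_R^{1/2}$. It meets each line in direction $e_a$ in at most $R^C$ intervals of length at most $4\eta_R^{1/2}$.

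By Borel–Cantelli, almost every $k\in Z$ satisfies $|s_R-s_{R+1}|\le C\eta_R^{1/2}$ for all large $R$. So $s_R$ converges, and by Step 2 its limit is $0$. For large $R$ we conclude that $|s_R|\le\eta_R^{1/3}$ on a set $Z_R$ with $|Z_R|\ge|Z|/2$.

*Step 4: almost critical values.* Let $E$ be the set of values which a branch $g$ takes where $|\nabla g|\le\eta_R^{1/3}$. Choose a preimage $k(\omega)$ of this kind semi-algebraically for $\omega\in E$. Then $\int_E|k'(\omega)|\,d\omega\le R^C$ by (S3), while $\nabla g\cdot k'(\omega)=1$. So $|E|\le R^C\eta_R^{1/3}$, and $E$ has at most $R^C$ components.

Consequently $f(Z_R)$ is covered by $R^C$ intervals of length $\eta_R^{1/4}$ with centers in $I$. If $f(k)$ lies in the interval with center $\omega$, then $\nu_R(k,\omega)\le C\eta_R^{1/4}<e^{-2\sqrt R}$. Theorem 3.4(b) gives $|Z_R|=\mathcal O(R^{-\infty})$ along a sequence, a contradiction. ∎

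### 4.3 Back to the physical representation

*Proof of Theorem 4.1.* Apply Proposition 4.2 with $\delta=2^{-j}$. The excluded measures are summable. So for almost every $A$, Section 4.2 applies to all but finitely many dyadic intervals $I$, and these cover some $(0,\omega_1]$.

(i) Consider a patch. By (4.2) and Whitney's extension theorem, $f$ is the restriction of a $C^1$ function with gradient $v$ on $Z$. Since $v\ne0$ almost everywhere, the measure $\Delta\mapsto|f^{-1}(\Delta)|$ is absolutely continuous.

Let $\Phi_\theta$ be the family of fields which corresponds to $\Phi(k)=1_Z(k)\psi(k)$. By (2.3),

$$
\int e^{2\pi ij\cdot\theta}\langle\Phi_\theta,1_\Delta(M_{A,\theta})\Phi_\theta\rangle_W\,d\theta=\int_{f^{-1}(\Delta)}\sum_m\bigl\langle(\widehat W\psi(k))_m,\Phi_{m-j}(k+A^Tj)\bigr\rangle\,dk .
$$

The right side is at most $Ce^{-c|j|}|f^{-1}(\Delta)|$ in modulus. Summing the Fourier series gives

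$$
\langle\Phi_\theta,1_\Delta(M_{A,\theta})\Phi_\theta\rangle_W\le C\,|f^{-1}(\Delta)|
$$

for almost every $\theta$ and all rational intervals $\Delta$. The spectral measure of $\Phi_\theta$ is therefore absolutely continuous.

The vectors $\Phi$ are total in the spectral subspace of the direct integral for $I$. Indeed, given $\Phi'\neq0$ in that subspace, measurable selection gives a patch on which $\operatorname{Re}\langle\Phi'(k),\widehat W\psi(k)\rangle>0$. A countable total family is total in almost every fiber, so the spectrum in $I$ is purely absolutely continuous.

Finally, the range of $\mathrm{Rot}$ is not closed, as its symbol shows. Neither is the range of $M_{A,\theta}$, so the spectrum accumulates at $0$. By symmetry it does so from both sides.

(ii) Write $M=M_{A,\theta}$. The operator $V_a=i[M,x_a]=(2\pi)^{-1}W_{A,\theta}^{-1}\Sigma(e_a)$ is bounded, and

$$
e^{itM}x_ae^{-itM}=x_a+\int_0^te^{isM}V_ae^{-isM}\,ds .
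$$

Writing $g(M)$ as a Fourier integral, we see that $x_a\Psi_\theta$ is bounded in $L^2$.

In the dual representation, the time averages of $V_a$ converge strongly on the spectral subspace for $(0,\omega_1]$. Their limit is $\sum_jP_j(k)V_aP_j(k)$, where the $P_j(k)$ are the eigenprojections. By Proposition 4.3, these three limit operators have no common kernel there. Dominated convergence in $k$ proves (4.1). ∎

## 5 Localized states in a band gap

From now on $M_0$ has a complete gap $(\omega_-,\omega_+)$, with $0<\omega_-<\omega_+$ both in its spectrum.

Let $\mathfrak B$ be the real Banach space of *profiles* $b=\mathrm{diag}(b_\varepsilon,b_\mu)$. Their two scalar entries are holomorphic for $|\operatorname{Im}r|<1$ and real on $\mathbb R^3$, and the norm is $\sup e^{|\operatorname{Re}r|}|b(r)|$. For $\lambda>0$, large $L$, and a twist or strain $T$ close to the identity matrix, we take

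$$
w(r)=1+\sum_{j\in\mathbb Z^3}b\bigl(L(r-j)\bigr),\qquad A=\frac\lambda L\,T . \tag{5.1}
$$

Then $w(Ax+\theta)=1+\sum_jb(\lambda T(x-x_j))$, with *centers* $x_j=A^{-1}(j-\theta)$. The modulation varies on the scale $\lambda^{-1}$ and has macroscopic period about $L$, as in [DL14b, Section 5.1].

Let $M^b_{T,y}$ and $K^b(T,y,\omega)$ be the operators for a single bump, with weight $W(x)(1+b(\lambda T(x-y)))$.

**Definition 5.1 (Pinning).** *For given $\lambda$, a profile $b$ with $\inf(1+b)>0$ is pinned on $I$ if no $\omega\in I$ is an eigenvalue of $M^b_{1,y}$ for all $y\in\mathbb R^3$ simultaneously.*

**Theorem 5.2 (Localized light).** *Let $b$ be pinned on a compact interval $I\subset(\omega_-,\omega_+)$. There is a cube $\mathcal U$ of matrices centered at the identity with the following property. For large $L$, all $T\in\mathcal U$ outside a set of measure $\mathcal O(L^{-\infty})$, and almost every $\theta$:*

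(i) *The spectrum of $M_{A,\theta}$ in $I$ is pure point. The eigenfunctions decay exponentially, at a rate independent of $L$.*

(ii) *There is $c>0$ such that every compactly supported $\Psi\in L^2$ satisfies*

$$
\sup_{t\in\mathbb R}\bigl\|e^{|x|^c}\,e^{-itM_{A,\theta}}\,1_I(M_{A,\theta})\Psi\bigr\|<\infty . \tag{5.2}
$$

(iii) *If some $M^b_{1,y}$ has spectrum in the interior of $I$, then so does $M_{A,\theta}$.*

### 5.1 From one bump to the superlattice

Let $K_0$ be the operator (2.1) for $w=1$. For $\omega\in I$ we have $K_0^{-1}=1+(\mathrm{Rot}-\omega W)^{-1}(\omega W-i)$. By the Combes–Thomas argument we can fix $\gamma_0$ so that the blocks of $K_0^{-1}$, $(\mathrm{Rot}-\omega W)^{-1}$ and $(\mathrm{Rot}-i)^{-1}$ are $\mathcal O(e^{-4\gamma_0|n-m|})$. For any bounded modulation $w$ and polynomially bounded $\psi$,

$$
\psi=K_0^{-1}K\psi+\omega(\mathrm{Rot}-\omega W)^{-1}W(w-1)\psi . \tag{5.3}
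$$

**Lemma 5.3.** *The spectrum of $M^b_{T,y}$ in the gap is discrete. If $b$ is pinned on $I$ and $\mathcal U$ is small, then for each $d$ there are $C,c>0$ such that*

$$
\Bigl|\Bigl\{|y|\le d:\ \inf_{\|\psi\|=1}\|K^b(T,y,\omega)\psi\|\le\nu\Bigr\}\Bigr|\le C\nu^c\qquad(T\in\mathcal U,\ \omega\in I,\ \nu>0).
$$

*Proof.* Suppose unit vectors $\psi^j$ tend weakly to $0$ and $K^b\psi^j\to0$. By (5.3) and the decay of $b$, their tails are uniformly small. Since $\Pi1_R$ is compact, $\Pi\psi^j\to0$, which contradicts Lemma 2.2. So the spectrum in the gap is discrete, and $K^b$ is Fredholm of index $0$.

By pinning and compactness, we can choose $\mathcal U$ so that for each $(T,\omega)\in\mathcal U\times I$ the operator $K^b$ is invertible for some real $y$.

Let $(T_0,y_0,\omega_0)$ be a point where $K^b$ is not invertible. Near it, form the Schur complement of $K^b(T,\bar y,\omega)^*K^b(T,y,\omega)$ on $\ker K^b(T_0,y_0,\omega_0)$, as in Section 8.2. Its determinant is continuous in all variables and holomorphic in $y$. On the set in question it is $\mathcal O(\nu^2)$.

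Apply the analytic Fredholm theorem along a line from $y_0$ to a point of invertibility. It shows that the determinant is non-zero at some real $y_1$ arbitrarily close to $y_0$. It stays bounded away from zero there for $(T,\omega)$ near $(T_0,\omega_0)$. Cartan's estimate (8.2) gives the claim locally, and compactness gives it globally. ∎

*Proof of Theorem 5.2.* On $\mathcal Q=\lambda\mathcal U/L$, the family $K$ is $CL$-tame. Distinct centers are at least $cL$ apart, and $|w-1|$ decays exponentially with the distance from the centers. By (5.3) there is a constant $d$ such that every site at distance more than $d$ from all centers is $(\gamma_0,C)$-regular.

For $R=L^{1/100}$ and $R=L^{1/10}$ put

$$
X:=\{\theta=-Ay\text{ in }\mathbb T^3\text{ for some }|y|\le d\}\cap Y^R .
$$

If a center $y$ lies within distance $d$ of the origin, the $R$-shell is regular, because $R^8\le L^{4/5}$. By Proposition 3.6, the origin is $(3\gamma_0/4,R^8)$-regular outside $X$.

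For $\theta=-Ay$ we have $\|(K-K^b)1_{R^7}\|\le Ce^{-cL}$. Lemma 5.3 with $\nu=2e^{-R^6/2}$ therefore gives $|X_{A,\omega}|\le e^{-R}$. The starting condition holds on all of $\mathcal Q$ at scale $N=\lceil L^P\rceil$, for every large fixed $P$ and $L\ge L(P)$. Theorem 3.4 removes a set of $T$ of measure at most $(L/\lambda)^9L^{-P}$. Together with Lemma 2.3, this proves (i).

Let $\psi^j$ be an orthonormal eigenbasis for $I$, and put $\alpha_j=\sup_n\langle n\rangle^{-2}\|\psi^j_n\|$. Lemma 2.3 gives $\sum_j\alpha_j^2<\infty$. By (3.3),

$$
\bigl\|1_{\{n\}}\,e^{-itM_{A,\theta}}1_I(M_{A,\theta})\,1_{\{z\}}\bigr\|\le C\sum_j\|\psi^j_n\|\|\psi^j_z\|\le C\,C_z\,e^{-|n|^c}\sum_j\alpha_j^2 .
$$

This proves (ii) with a smaller $c$.

For (iii), take an eigenvector of $M^b_{1,y}$ with eigenvalue in the interior of $I$. It is an arbitrarily good approximate eigenvector of $M_{A,-Ay}$ once $\mathcal U$ is small and $L$ is large. For almost every $T$, the orbits $\theta+A\mathbb Z^3$ are dense. Since $K$ is norm continuous in $\theta$ and $\|K^{-1}\|$ is constant on orbits, the spectrum is then independent of $\theta$. ∎

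### 5.2 Pinning is generic

**Assumption 5.4 (Standing waves at the band edge).** *There are $j\in\mathbb Z^3\setminus\{0\}$ and $\alpha\in\mathbb R$ such that every non-zero Bloch wave of $M_0$ with real quasi-momentum and frequency $\omega_+$ satisfies*

$$
\int_{[0,1)^3}\cos(2\pi j\cdot y+\alpha)\ \overline{\mathbf E}\cdot\varepsilon\mathbf E\;dy>0 .
$$

Suppose the edge is attained by a single Bloch wave, or by a time-reversed pair at distinct quasi-momenta. Then the assumption says only that the electric energy density is not constant.

**Proposition 5.5.** *Under Assumption 5.4 there is $\kappa\in(0,1)$ with the following property. For every $\lambda>0$ and every compact interval $I$ in the upper half of the gap, the profiles pinned on $I$ are open and dense in $\{b\in\mathfrak B:\sup_{\mathbb R^3}|b|<\kappa\}$. The same holds within the subspace $b_\mu=0$.*

*Proof.* Openness follows from the stability of invertibility and the compactness of $I$.

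Let $F$ be multiplication by $\mathrm{diag}(\cos(2\pi j\cdot x+\alpha),0)$. It acts on each Bloch fiber separately. The fibers of $M_0$ vary continuously and have discrete spectrum near $\omega_+$. By compactness, $\langle\Psi,WF\Psi\rangle\ge2c\|\Psi\|^2$ on the spectral subspace of $M_0$ for a small window around $\omega_+$. Hence there is $\kappa_1>0$ such that

$$
\|(M_0-\omega_+)\Psi\|\le\kappa_1\|\Psi\|\quad\Longrightarrow\quad\langle\Psi,WF\Psi\rangle\ge c\|\Psi\|^2 . \tag{5.4}
$$

An eigenvector of $M^b_{1,y}$ with eigenvalue $\omega\in I$ satisfies $(M_0-\omega)\Psi=\omega\, b(\lambda(\cdot-y))\Psi$. So $\omega_+-\omega\le\omega_+\kappa$, and (5.4) applies to it if $\kappa$ is small.

Choose $y_*$ with $j\cdot y_*=\frac12$, and consider the profile

$$
\beta(r)=\mathrm{diag}\bigl(\cos(2\pi j\cdot r/\lambda+\alpha)\,e^{-\epsilon\,r\cdot r},\,0\bigr)\in\mathfrak B .
$$

As $\epsilon\to0$, multiplication by $\beta(\lambda(x-y))$ tends strongly to $F$ for $y=0$ and to $-F$ for $y=y_*$. Each of the two operators $M^b_{1,0}$ and $M^b_{1,y_*}$ has finitely many eigenvalues in $I$, counted with multiplicity. For small $\epsilon$, the form $\langle\Psi,W\beta\Psi\rangle$ is thus positive definite on each of these eigenspaces for $y=0$, and negative definite for $y=y_*$.

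Replace $b$ by $b+s\beta$. By analytic perturbation theory, the eigenvalues move at $s=0$ with slopes

$$
-\omega\,\frac{\langle\Psi,W\beta\Psi\rangle}{\langle\Psi,W(1+b)\Psi\rangle}
$$

for suitable eigenvectors $\Psi$. They decrease for $y=0$ and increase for $y=y_*$. For small $s>0$ the two operators have no common eigenvalue in $I$, so $b+s\beta$ is pinned. ∎

**Proposition 5.6.** *Every crystal with a complete gap satisfies Assumption 5.4 after a periodic deformation which is arbitrarily $C^1$-close to the identity and leaves the spectrum unchanged.*

*Proof.* For small $s>0$ and large $n\in\mathbb N$, let $h(x)=x+\frac s{2\pi n}\sin(2\pi nx_1)\,e_1$. Define $\varepsilon'\circ h=Dh\,\varepsilon\,Dh^T/\det Dh$, and $\mu'$ likewise. The substitution $\mathbf E'\circ h=Dh^{-T}\mathbf E$, $\mathbf H'\circ h=Dh^{-T}\mathbf H$ is a unitary equivalence of the Maxwell operators, and it commutes with lattice translations. Moreover,

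$$
\int\cos(2\pi ny_1)\,\overline{\mathbf E'}\cdot\varepsilon'\mathbf E'\,dy=\int\cos\bigl(2\pi ny_1+s\sin(2\pi ny_1)\bigr)\,\overline{\mathbf E}\cdot\varepsilon\mathbf E\,dy .
$$

The densities $\overline{\mathbf E}\cdot\varepsilon\mathbf E$ of the edge waves, normalized to mass $1$, form a compact subset of $L^1$. As $n\to\infty$, the right side therefore tends uniformly to the mean of $\cos(t+s\sin t)$. This mean is $-s/2+\mathcal O(s^2)$. Take $j=ne_1$ and $\alpha=\pi$. ∎

## 6 The Anderson transition

Theorem 4.1 places no restriction on the period or the strength of the modulation. It therefore applies to the media of Section 5, and the main result follows.

**Theorem 6.1 (Anderson transition for light).** *Suppose the crystal has a complete gap and satisfies Assumption 5.4. Let $b^0\in\mathfrak B$ satisfy $\sup_{\mathbb R^3}|b^0|<\kappa$. Let $I$ be a compact interval in the upper half of the gap whose interior contains*

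$$
\omega_*=\omega_+\bigl((1+b^0_\varepsilon(r_0))(1+b^0_\mu(r_0))\bigr)^{-1/2}
$$

*for some $r_0\in\mathbb R^3$. Then $b^0$ has a neighborhood $\mathcal O$ such that for every sufficiently small $\lambda>0$, and every $b$ in an open dense set $\mathcal O_\lambda\subset\mathcal O$, the following holds.*

*There is a cube $\mathcal U$ centered at the identity such that for large $L$, all $T\in\mathcal U$ outside a set of measure $\mathcal O(L^{-\infty})$, and almost every $\theta$, the Maxwell operator with modulation (5.1) has*

(i) *non-empty, purely absolutely continuous spectrum in an interval $(0,\omega_1]$, with ballistic transport in the sense of (4.1), and*

(ii) *non-empty pure point spectrum in $I$, with exponentially decaying eigenfunctions and dynamical localization (5.2).*

*The statement remains true if only the permittivity is modulated.*

*Proof.* Freezing the modulation at the value $1+b^0(r_0)$ multiplies the spectrum of $M_0$ by $\omega_*/\omega_+$. So the frozen crystal has compactly supported approximate eigenvectors at $\omega_*$.

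Fix one whose error is small compared with the distance from $\omega_*$ to $\partial I$. For small $\lambda$ and $b$ near $b^0$, it is also an approximate eigenvector of $M^b_{1,y}$ with $y=-r_0/\lambda$. Hence that operator has spectrum in the interior of $I$.

Proposition 5.5 and Theorem 5.2 now give (ii). For fixed $b$, $\lambda$ and $L$, the function $w$ in (5.1) is analytic and independent of $T$. Theorem 4.1 gives (i) after the removal of a null set of $T$. ∎

One may take $b^0=\mathrm{diag}(h\,e^{-r\cdot r},0)$ with arbitrarily small $h>0$. Crystals with real weights and a complete gap exist [Fil03], so Proposition 5.6 gives an unconditional statement.

**Corollary 6.2.** *There are three-dimensional crystals with real weights in which arbitrarily weak and arbitrarily slow analytic modulations of the permittivity produce both regimes of Theorem 6.1.*

## 7 Discussion, comparison with literature and outlook

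The two regimes have different mechanisms. At low frequencies the constant-frequency surface is very small, so scattering by the modulation rarely connects two of its points. Waves then localize in momentum. In the gap, the bumps sit at inequivalent positions in the crystal. This detunes them by more than their tunneling amplitude, and waves localize in space.

### 7.1 Existing literature

**Photonic crystals.** Of the questions raised in [DL14b], ray optics was treated in [DL17], and a bulk–interface correspondence for gyrotropic crystals was proved in [FS26]. Our results address the spectral consequences of incommensurability.

Figotin and Klein [FK97] proved localization in the gaps of *randomly* perturbed crystals; their work does not establish extended states. Localization and delocalization have been observed in two-dimensional photonic moiré lattices [WZC+20]. For acoustic operators at low frequencies, homogenization gives lower bounds on the spreading of possible eigenfunctions [DG23]. We know of no earlier proof of either spectral regime for a genuinely three-dimensional quasi-periodic Maxwell operator.

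**Quasi-periodic Schrödinger operators.** The transition and the duality go back to Aubry and André [AA80]; see also [GJLS97]. On the line, localization at low energies [FSW90] and absolute continuity at high energies [Eli92] are known, and Fedotov and Klopp [FK02] found transitions in adiabatically modulated crystals. Separable sums carry one-dimensional results over to higher-dimensional Schrödinger operators. No such separation is available for (1.2).

In higher dimensions, absolutely continuous spectrum was constructed on the lattice at small coupling by Krüger [Krü13], and in the continuum at high energies by Karpeshina, Parnovski and Shterenberg [KPS20]. A route from dual localization to absolute continuity on the lattice, due to Bourgain, Jitomirskaya and Parnovski, is announced in [JLS20].

**Methods.** The closest precursors of Section 3 are [BGS02, Bou07, JLS20], which treat scalar lattice operators at large coupling. The use of regular shells, of a matrix-valued Cartan estimate with two preceding scales, and of semi-algebraic elimination of frequencies comes from these works. Lemmas 8.1 and 8.2 are versions of [Bou07, Lemma 1.18] and [Bou05, Lemma 9.9]. Their theorems do not apply to $K$ or $\widehat K$, which have infinite-dimensional fibers, hopping that depends on all parameters, and no large diagonal part.

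Our proof of Lemma 8.1 uses the double sampling argument of [VC71]. Step 4 of Proposition 4.3 is a case of Yomdin's quantitative Sard theorem [Yom83]; Goldstein and Schlag [GS08] used an argument of Sard type for the density of states in one dimension. Bounds of the form (3.3) were introduced in [GK06]. The passage from velocities to ballistic motion follows [AK98, Kac16].

### 7.2 Future research

**The intermediate range.** Theorem 6.1 does not locate a mobility edge. It says nothing about the spectrum between $\omega_1$ and $I$, and the two regimes may be separated by spectral gaps.

**Other limits.** We take $L$ large after fixing $\lambda$. For a fixed analytic modulation and $\lambda\to0$, one expects both detuning and tunneling to be exponentially small. Deciding the spectral type there would require a comparison of the two rates. Exceptional phases and prescribed Diophantine matrices $A$ also remain untreated.

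## 8 Technical results and missing proofs

### 8.1 Proof of Lemma 2.3

Write $\mathrm{Rot}$ and $W$ for the operators of the chosen representation. Let $\rho$ be multiplication by $(1+\epsilon|n|)^{-2}$. The blocks of $K$ decay exponentially, so $\|K-\rho K\rho^{-1}\|\le C\epsilon$. On the domain of $M$ we have $K=(\mathrm{Rot}-i)^{-1}W(M-\omega)$, and the blocks of the prefactor decay exponentially too. For small $\epsilon$, Lemma 2.2 applied to $\rho\psi$ gives

$$
\|\rho\psi\|\le C\|\rho(M-\omega)\psi\|+C\|\Pi\rho\psi\| .
$$

If $\psi$ has spectral support within $1/(2C)$ of $\omega$, iteration yields

$$
\|\rho\psi\|\le\sum_{j\ge0}C^{j+1}\|\Pi\rho(M-\omega)^j\psi\| .
$$

Since $\Pi\rho$ is Hilbert–Schmidt, so is the restriction of $\rho$ to this spectral subspace. Covering $I$ proves the first claim.

It follows that $\Delta\mapsto\rho1_\Delta(M)W^{-1}\rho$ is a positive trace class measure on $I$. It has a density $\Gamma(\omega)$ of trace $1$ with respect to its trace measure $\mathfrak m$. Since $K(\omega)$ is affine in $\omega$, the spectral theorem gives $\int_\Delta\rho K(\omega)\rho^{-1}\Gamma(\omega)\,d\mathfrak m=0$ for all $\Delta$.

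For $\mathfrak m$-almost every $\omega$, the range of $\rho^{-1}\Gamma(\omega)$ thus contains a non-zero solution of $K\psi=0$ of size $\mathcal O(\langle n\rangle^2)$. By hypothesis it is an eigenvector. So $\mathfrak m$ is carried by the countable set of eigenvalues. ∎

### 8.2 Resonances and regular shells

We use two standard tools. First, suppose the compression of a bounded operator $G$ to a subspace of finite codimension has an inverse of norm at most $\beta$. Let $S$ be the Schur complement on the orthogonal complement. Block inversion gives

$$
\|S^{-1}\|\le\|G^{-1}\|\le\beta+(1+\beta\|G\|)^2\|S^{-1}\| . \tag{8.1}
$$

Second, let $f$ be holomorphic on the complex ball of radius $4r$ around $\theta_1\in\mathbb R^3$. Suppose $|f|\le e^H$ there and $|f(\theta_1)|\ge e^{-H}$, where $H\ge1$. Cartan's estimate [Lev96, Lecture 11], applied on each line through $\theta_1$, gives

$$
\bigl|\{\theta\in\mathbb R^3:|\theta-\theta_1|\le2r,\ |f(\theta)|\le e^{-u}\}\bigr|\le Cr^3e^{-cu/H}. \tag{8.2}
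$$

**Proof of Lemma 3.5.** The operator $K'=1_{D+u^2}K1_D$ differs from $K1_D$ by less than $e^{-3u}$. By (T2), $G(p)=K'(\bar p)^*K'(p)$ is holomorphic and bounded by $CN^2$ on a complex $(NDu)^{-C}$-neighborhood of $\mathcal P$.

Cover $\mathcal P$ by $(NDu)^C$ small cubes. For each cube, take the subspace from (T3) at its center. If the cubes are small enough, the compression of $G$ to this subspace has an inverse of norm at most $2N^2$ on the concentric polydisc of tenfold size. The Schur complement $S(p)$ is a holomorphic matrix of size $m\le ND^3$, bounded by $CN^6$.

A Taylor polynomial $\tilde S$ of degree $Cu$ approximates $S$ on the cube to within $e^{-3u}$. On that cube define $Y$ by

$$
|\det\tilde S|^2\le e^{-3u}\,\|\operatorname{adj}\tilde S\|_{\mathrm{HS}}^2 ,
$$

a polynomial inequality of degree at most $Cum$. (If $m=0$, take $Y$ empty there.)

If $\nu_D\le e^{-u}$, then (8.1) bounds the least singular value of $\tilde S$ by $CN^8e^{-2u}\le e^{-3u/2}$, so the inequality holds. Conversely, the inequality bounds this singular value by $\sqrt m\,e^{-3u/2}$. Then (8.1) gives $\nu_D\le e^{-u/2}$. ∎

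**Proof of Proposition 3.6.** Put $D=R^7$ and $\gamma'=\gamma(1-3/R)$. Let $a=[\psi]_{0,\gamma'}$ and $f=[K\psi]_{0,\gamma'}$.

Apply (3.1) at a site $x$ with $D/2\le|x|\le2D$. The sites $|z|\le R$ contribute at most $e^{-\gamma D/2+2\gamma R}a$. The sites $|z|>R^8$ contribute at most $e^{2\gamma D-(\gamma-\gamma')R^8}a=e^{-\gamma D}a$. Hence

$$
\|\psi_x\|\le e^{-\gamma D/3}a+2e^{t+2\gamma D}f\qquad(D/2\le|x|\le2D).
$$

The column $x$ of the commutator $[K,1_D]$ has norm at most $CNe^{-3\gamma_0||x|-D|}$. For the remaining $x$, the bound $\|\psi_x\|\le e^{\gamma_0|x|}a$ thus gives a total contribution of at most $CND^3e^{-\gamma_0D}a$. From $K1_D\psi=1_DK\psi+[K,1_D]\psi$ we obtain

$$
\|K1_D\psi\|\le e^{-\gamma D/4}a+e^{3\gamma D}f .
$$

Since $\nu_D>e^{-R^6}$, it follows that $\|\psi_0\|\le e^{R^6}\|K1_D\psi\|\le a/2+e^{R^8}f$. ∎

**Proof of Proposition 3.7.** Fix $A$ and $\omega$, put $D=R^7$, and let $\theta_0\notin X^R_{A,\omega}$. For $\psi$ supported in $Q_D$, (3.1) gives

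$$
\|\psi_x\|\le e^{-\gamma R}\|\psi\|+2e^{t_1}\|K\psi\|\qquad(|x|>2R).
$$

Suppose also that $1_{2R}\psi$ lies in the subspace from (T3). Then $\|1_{2R}\psi\|\le N\|K\psi\|+CN^2\|(1-1_{2R})\psi\|$. Since $t_1\ge(\log N)^2$, we conclude that $\|K\psi\|\ge e^{-2t_1}\|\psi\|$ on a subspace of codimension $m\le8NR^3$.

Let $G(\theta)=1_DK(\bar\theta)^*K(\theta)1_D$ and $r=e^{-5t_1}$. On the complex ball $|\theta-\theta_0|\le5r$, the compression of $G$ to that subspace has an inverse of norm at most $2e^{4t_1}$. Its Schur complement satisfies $\|S\|\le e^{5t_1}$, so $|\det S|\le e^{5Nm}$.

The phases $\theta$ with $\theta+An\in(X_2)_{A,\omega}$ for some $n\in Q_D$ have measure at most $(2D+1)^3e^{-16t_1}<r^3$. So there is a real $\theta_1$ within $r$ of $\theta_0$ at which all of $Q_D$ is $(\gamma,t_2)$-regular. By (3.2), $\nu_D(\theta_1)\ge e^{-2N}$, and hence $|\det S(\theta_1)|\ge e^{-4Nm}$.

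Note that $5Nm\le40R^4$. At points of $Y^R$ in the ball we have $\|G^{-1}\|\ge e^{R^6}$, and (8.1) gives $|\det S|\le e^{-R^6/4}$. By (8.2), such points within $r$ of $\theta_0$ have measure at most $Cr^3e^{-cR^2}$. The complement of $X^R_{A,\omega}$ is covered by $Cr^{-3}$ of these balls. ∎

### 8.3 Elimination of multiple resonances

We use the following facts about semi-algebraic sets in a bounded number of variables [BPR06, Chapters 5, 7, 11 and 14]. The complexity of a function is that of its graph, and the constants depend only on the number of variables.

* (S1) A set defined by a first-order formula whose polynomials have degrees adding up to $B$ has complexity at most $B^C$. It has at most $B^C$ connected components.
* (S2) A family of $s$ polynomials of degree at most $B$ in $r$ variables realizes at most $C(sB)^r$ sign patterns.
* (S3) A function of complexity $B$ is $C^1$ on an open set of full measure in its domain. On any line, its domain splits into at most $B^C$ points and intervals on which it is $C^1$ and monotone.
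* (S4) A bounded set of complexity $B$ admits a selection of complexity $B^C$ over any coordinate projection. If its sections in the last variable are finite, it is a union of at most $B^C$ graphs of complexity $B^C$.

One consequence will be used repeatedly. For a subset $Z$ of a unit cube in $\mathbb R^3$ with complexity $B$,

$$
Z\text{ contains no cube of side }\rho\quad\Longrightarrow\quad|Z|\le B^C\rho . \tag{8.3}
$$

To see this, replace $Z$ by $\{x:x+[0,\rho]e_a\subset Z\}$ for $a=1,2,3$ in turn. Each step removes measure at most $B^C\rho$ by (S1), and nothing remains at the end.

**Lemma 8.1.** *Let $X\subset\mathbb T^3\times\mathbb R^r$ have complexity $B$, and suppose $|X_u|\le\eta\le1$ for all $u\in\mathbb R^r$. Then the tuples $(y_0,\dots,y_r)$ whose entries all lie in a common section $X_u$ have measure at most $B^C\eta$.*

*Proof.* Draw $y_0,\dots,y_r$ and $J=\lfloor1/\eta\rfloor$ further points independently and uniformly. By (S2) there are at most $C(B^2J)^r$ different *traces* $\{i:y_i\in X_u\}$.

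Call a set of $r+1$ indices *isolated* if it lies in a trace with at most $r+2$ elements. There are at most $C(B^2J)^r$ isolated sets. By symmetry, $\{0,\dots,r\}$ is isolated with probability at most

$$
C(B^2J)^r\Big/\binom{J+r+1}{r+1}\le CB^{2r}/J .
$$

Now suppose $y_0,\dots,y_r\in X_u$, and fix such a $u$. By Markov's inequality, with probability at least $\frac12$ at most one further point lies in $X_u$. In that event $\{0,\dots,r\}$ is isolated. ∎

From here on, *negligible* means bounded by $Ce^{-c(\log N)^2}$. This property survives taking fixed roots and multiplying by fixed powers of $N$.

**Lemma 8.2.** *There is an absolute $q_0$ with the following property. Let $S\subset\mathcal Q\times\mathbb T^3$ have complexity at most $B$, where $N\le B\le N^P$, and let its sections $S_A$ be uniformly negligible. For large $N$,*

$$
\bigl|\{A:\ (A,An)\in S\text{ for some }B^{q_0}\le|n|\le N^P\}\bigr|\le2/B .
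$$

*Proof.* Let $\eta$ be a negligible bound for the sections, and put $\rho=\eta^{1/6}$. Fix all columns of $A$ except the $i$-th, which we call $a$. Let $\mathcal N$ be the set of $a$ for which there are $y\in[0,1]^3$ and a real $\sigma$ with $|\sigma|\le B^{-q_0}$ such that

$$
(a+\sigma h,\ y+h)\in S\qquad\text{for all }|h|\le\rho .
$$

We claim $|\mathcal N|\le1/(3B)$. Choose $y(a)$ and $\sigma(a)$ by (S4). By (S3),

$$
\int_{\mathcal N}(|Dy|+|\nabla\sigma|)\,da\le B^{C_1},
$$

with $C_1$ independent of $q_0$. If the claim fails, both functions are $C^1$ with derivatives at most $6B^{C_1+1}$ on an open set of measure at least $1/(6B)$.

Take $q_0=C_1+2$. On this open set the map $(a,h)\mapsto(a+\sigma(a)h,\,y(a)+h)$ has Jacobian

$$
\det(1+h\otimes\nabla\sigma-\sigma Dy)\ge\tfrac12 .
$$

Its preimages there are isolated, so by (S1) each point has at most $B^C$ of them. Its image lies in $S$. The area formula gives $\rho^3\le B^C\eta$, which is false for large $N$. This proves the claim.

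Now let $|n_i|=|n|\ge B^{q_0}$. Replacing $a$ by $a+h/n_i$ replaces $An$ by $An+h$. So the set $\{a\notin\mathcal N:(A,An)\in S\}$ contains no cube of side $2\rho$, since its center would belong to $\mathcal N$. By (8.3) this set is negligible. Sum over $n$, integrate over the other columns, and sum over $i$. ∎

**Proof of Proposition 3.8.** We first arrange that *all* sections of $X_1$ are negligible. Let $\eta=e^{-(\log N)^2}$. Discard the part of $X_1$ above those $A$ for which some $(X_1)_{A,\omega}$ contains a cube of side $2\eta^{1/3}$. This changes nothing above $\mathcal A$. The resulting set $X$ has complexity at most $N^C$, and its sections are negligible by (8.3).

(i) Let $S_5$ be the set of $(A,y_1,\dots,y_5)$ for which there is $(\theta,\omega)$ with $(A,\theta+y_j,\omega)\in X$ for all $j$. By Lemma 8.1 with $r=4$, its sections over each $A$ are uniformly negligible.

Define $S_4,\dots,S_1$ recursively. If $\eta_j$ is a negligible bound for $|(S_j)_A|$, let $S_{j-1}$ consist of those $(A,y_1,\dots,y_{j-1})$ above which $S_j$ contains a cube of side $\eta_j^{1/6}$. Then $|(S_{j-1})_A|\le\eta_j^{1/2}$. Above the complement of $S_{j-1}$, the sections of $S_j$ are negligible by (8.3). All these sets have complexity at most $N^C$.

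Put $S_1'=S_1$. For $j\ge2$, let $S_j'$ be the set of $(A,y)$ for which there are $n_l$ in the $R_l$-shells, $l<j$, with

$$
(A,An_1,\dots,An_{j-1})\notin S_{j-1},\qquad(A,An_1,\dots,An_{j-1},y)\in S_j .
$$

Each $S'_j$ has negligible sections and complexity at most $R_{j-1}^{C_2}$, where $R_0=R$ and $C_2\ge2$ does not depend on $q$. Take $q\ge C_2q_0$ and apply Lemma 8.2 with a larger exponent $P$. Outside a set of $A$ of measure $10R^{-2}\le1/R$, we get $(A,An)\notin S_j'$ for all $j$ and all $n$ in the $R_j$-shell.

Suppose that for such an $A$, some $(A,\theta,\omega)$ lies in all five sets $X^{R_j}$. Then $(A,An_1,\dots,An_5)\in S_5$ for suitable $n_j$ in the shells. For the least $j$ with $(A,An_1,\dots,An_j)\in S_j$ we have $(A,An_j)\in S_j'$, a contradiction.

(ii) Let $\tilde X$ be the set of $p$ with $(A,\theta+Am,\omega)\in X$ for some $|m|\le N$. Let $S$ be the set of $(A,\theta,y)$ such that $\theta$ and $\theta+y$ lie in a common section $\tilde X_{A,\omega}$. By Lemma 8.1 with $r=1$, we have $|S_A|\le\eta'$ with $\eta'$ negligible.

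Discard the pairs $(A,\theta)$ above which $S$ contains a cube of side $(\eta')^{1/6}$. They have negligible measure, and the remaining sections $S_{A,\theta}$ are negligible by (8.3). For each fixed $\theta$, apply Lemma 8.2 with $B=N^{C_3}$, where $C_3$ is absolute. Taking $q\ge C_3q_0$ and integrating over $\theta$ completes the proof. ∎

## References

[AA80] S. Aubry and G. André. *Analyticity breaking and Anderson localization in incommensurate lattices.* Ann. Israel Phys. Soc. **3**, 1980.

[AK98] J. Asch and A. Knauf. *Motion in periodic potentials.* Nonlinearity **11**, 1998.

[BGS02] J. Bourgain, M. Goldstein and W. Schlag. *Anderson localization for Schrödinger operators on $\mathbb Z^2$ with quasi-periodic potential.* Acta Math. **188**, 2002.

[Bou05] J. Bourgain. *Green's Function Estimates for Lattice Schrödinger Operators and Applications.* Princeton University Press, 2005.

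[Bou07] J. Bourgain. *Anderson localization for quasi-periodic lattice Schrödinger operators on $\mathbb Z^d$, $d$ arbitrary.* Geom. Funct. Anal. **17**, 2007.

[BPR06] S. Basu, R. Pollack and M.-F. Roy. *Algorithms in Real Algebraic Geometry.* 2nd edition, Springer, 2006.

[DG23] M. Duerinckx and A. Gloria. *Large-scale dispersive estimates for acoustic operators: homogenization meets localization.* Preprint, 2023.

[DL14a] G. De Nittis and M. Lein. *The perturbed Maxwell operator as pseudodifferential operator.* Doc. Math. **19**, 2014.

[DL14b] G. De Nittis and M. Lein. *Effective light dynamics in perturbed photonic crystals.* Commun. Math. Phys. **332**, 2014. arXiv:1307.1642.

[DL17] G. De Nittis and M. Lein. *Derivation of ray optics equations in photonic crystals via a semiclassical limit.* Ann. Henri Poincaré **18**, 2017.

[Eli92] L. H. Eliasson. *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation.* Commun. Math. Phys. **146**, 1992.

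[Fil03] N. Filonov. *Gaps in the spectrum of the Maxwell operator with periodic coefficients.* Commun. Math. Phys. **240**, 2003.

[FK97] A. Figotin and A. Klein. *Localization of classical waves II: electromagnetic waves.* Commun. Math. Phys. **184**, 1997.

[FK02] A. Fedotov and F. Klopp. *Anderson transitions for a family of almost periodic Schrödinger equations in the adiabatic case.* Commun. Math. Phys. **227**, 2002.

[FS26] T. Feistl and H. Schulz-Baldes. *Bulk-interface correspondence for lossless topological photonic crystals.* arXiv:2612.01223.

[FSW90] J. Fröhlich, T. Spencer and P. Wittwer. *Localization for a class of one dimensional quasi-periodic Schrödinger operators.* Commun. Math. Phys. **132**, 1990.

[GJLS97] A. Gordon, S. Jitomirskaya, Y. Last and B. Simon. *Duality and singular continuous spectrum in the almost Mathieu equation.* Acta Math. **178**, 1997.

[GK06] F. Germinet and A. Klein. *New characterizations of the region of complete localization for random Schrödinger operators.* J. Stat. Phys. **122**, 2006.

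[GS08] M. Goldstein and W. Schlag. *Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues.* Geom. Funct. Anal. **18**, 2008.

[JLS20] S. Jitomirskaya, W. Liu and Y. Shi. *Anderson localization for multi-frequency quasi-periodic operators on $\mathbb Z^d$.* Geom. Funct. Anal. **30**, 2020. arXiv:1908.03805.

[Joh87] S. John. *Strong localization of photons in certain disordered dielectric superlattices.* Phys. Rev. Lett. **58**, 1987.

[Kac16] I. Kachkovskiy. *On transport properties of isotropic quasiperiodic XY spin chains.* Commun. Math. Phys. **345**, 2016.

[KPS20] Y. Karpeshina, L. Parnovski and R. Shterenberg. *Bethe–Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schrödinger operators.* Preprint, 2020.

[Krü13] H. Krüger. *Absolutely continuous spectrum for quasi-periodic Schrödinger operators.* arXiv:1306.4395.

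[Lev96] B. Ya. Levin. *Lectures on Entire Functions.* American Mathematical Society, 1996.

[VC71] V. Vapnik and A. Chervonenkis. *On the uniform convergence of relative frequencies of events to their probabilities.* Theory Probab. Appl. **16**, 1971.

[WZC+20] P. Wang et al. *Localization and delocalization of light in photonic moiré lattices.* Nature **577**, 2020. arXiv:2009.08131.

[Yom83] Y. Yomdin. *The geometry of critical and near-critical values of differentiable mappings.* Math. Ann. **264**, 1983.
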